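\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{klem}{Key-Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Spec}{\mathop{\mathrm{Spec}}\nolimits}

\begin{document}

\title{On Newton Polygons of Curves of Given $p$--Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the generic curve in every component of every $p$--rank stratum of $\M_g$ has the lowest Newton polygon allowed by its $p$--rank, as expected by Achter and Pries; for odd $p$ the same holds for hyperelliptic curves. Using a distinguished differential to reduce the formal Jacobian to a single equation, we also construct curves of genus $g$ with a one-dimensional formal summand of height $g$, and show that every Newton polygon of codimension at most $2g/3$ belongs to a smooth curve, in every characteristic.
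\end{abstract}

\section{Introduction}

In \cite{FvdG} Faber and van der Geer showed that the locus $\M_g^f$ of smooth curves of genus $g$ and $p$--rank $f$ in characteristic $p$ is non-empty and of pure codimension $g-f$ in $\M_g$. For odd $p$, Glass and Pries \cite{GP} obtained the same codimension for the corresponding locus $\HH_g^f$ in the moduli space $\HH_g$ of hyperelliptic curves.

The $p$--rank is only the length of the horizontal segment of the Newton polygon. For abelian varieties the finer stratification by Newton polygons is well understood through the work of Oort \cite{O00,O01}, but for most polygons it is not known whether they belong to any smooth curve; see the surveys \cite{P19,P25b}.

\bigskip

The first question about this refinement was taken up in \cite{AP3} by Achter and Pries. Write $\ord$ and $\nu_1$ for the polygons of an ordinary and of a supersingular elliptic curve, and for $r\geq2$ let $\nu_r$ have the slopes $1/r$ and $1-1/r$, each with multiplicity $r$. The lowest polygon of dimension $g$ and $p$--rank $f$ is $\ord^f\oplus\nu_{g-f}$, and Achter and Pries formulated the expectation that it is the generic polygon on every component of $\M_g^f$. They proved this for $g-f\leq3$, and showed that the polygon occurs for $g-f=4$.

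Even the existence of a smooth curve with polygon $\nu_g$ has been known in all characteristics only for $g\leq4$; further cases require conditions on $p$, see \cite{LMPT,P25a}. For hyperelliptic curves, the case of genus three is due to Oort \cite{O91}, and in higher genus no component of $\HH_g^0$ is supersingular \cite{AP2}. The obstacle to an induction is that one has to decide whether the polygon changes when a supersingular elliptic tail is smoothed within the $p$--rank zero locus, and a count of dimensions does not detect this.

\bigskip

This note confirms the expectation for all $g$, $f$ and $p$. The argument has a parallel in the construction of topological automorphic forms by von Bodecker and Thyssen \cite{vBT}. On a family of hyperelliptic curves they single out a differential that does not vanish at a marked branch point, and use it to trade the formal Jacobian for a single power series. Heights are then read off from the coefficients: one coefficient vanishes modulo $p$, another is divisible by $p$ exactly once, and Landweber's regularity criterion follows. Their differential is an eigenvector of an automorphism. A general curve has no automorphisms; our differential is singled out by the Cartier operator.

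\bigskip

We first recall what is needed about Newton strata, and Oort's normal form for a $p$--divisible group of $a$--number one.

Next we consider a curve $C$ of $a$--number one with a supersingular elliptic curve attached to it. We express the Newton polygon of any deformation through one series in $F$ and $F^{-1}$, and relate the parameters of this series to the values of the differentials of $C$ at the nodes.

If $C$ has $p$--rank zero and the distinguished differential does not vanish at the node, then on every smoothing of $p$--rank zero the constant coefficient of the series is not divisible by $p^2$. This is our Key-Lemma, and it leads to the following result.

\begin{thmA}
Let $p$ be a prime, $g\geq2$ and $0\leq f<g$. The generic point of every irreducible component of $\M_g^f$ has Newton polygon $\ord^f\oplus\nu_{g-f}$ and $a$--number one. If $p$ is odd, the same holds for every irreducible component of $\HH_g^f$.
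\end{thmA}

Placing the node at a zero of the distinguished differential instead, we obtain a splitting of the kind used in \cite{vBT}. Other curves with one-dimensional formal summands appear in \cite{GM,Rav,vBT2}, where the summand comes from automorphisms. The genus below is the smallest possible for the given height.

\begin{cor*}
For every prime $p$ and every $g\geq3$ there is a smooth curve of genus $g$ over $\overline{\FF}_p$ whose formal Jacobian is the product of a one-dimensional formal group of height $g$ and its Serre dual.
\end{cor*}

Finally, we verify an analogue of Landweber's criterion for deeper strata. For a symmetric Newton polygon $\xi$ of dimension $g$ put
\[
c(\xi)=\sum_{i=1}^g\lceil\xi(i)\rceil,\qquad
b(\xi)=\sum_{1\leq i\leq g,\ \xi(i)>1}\lceil\xi(i)\rceil .
\]
The first number is the codimension of the stratum of $\xi$ in $\mathcal A_g$.

\begin{thmB}
Let $p$ be a prime and let $\xi$ be a symmetric Newton polygon of dimension $g\geq2$ whose $p$--rank is at least $b(\xi)$. Then the locus in $\M_g$ of curves with polygon $\xi$ is non-empty and has a component of the expected codimension $c(\xi)$.
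\end{thmB}

\begin{cor*}
In every characteristic, every symmetric Newton polygon $\xi$ of dimension $g\geq 2$ with $c(\xi)\leq2g/3$ belongs to a smooth curve of genus $g$.
\end{cor*}

\subsubsection*{Remarks}

The most general earlier existence result known to us is Pries' theorem that every polygon of $p$--rank at least $g-4$ occurs \cite{P25a}; these polygons have codimension at most six. For special polygons and primes, cyclic covers reach much higher codimension \cite{LMPT2,KM}. We do not expect the bound $2g/3$ to be sharp, since a count of dimensions leaves room up to $3g-3$. For earlier results on generic $a$--numbers see \cite{P09}.

The hypothesis that $p$ is odd cannot be dropped from the hyperelliptic part of Theorem A: the first slope of a hyperelliptic curve of genus $g\geq3$ and $2$--rank zero is at least $1/\lfloor\log_2(g+1)+1\rfloor$ by \cite{SZ}.

\section{Preliminaries}

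This section fixes notation and states the results we quote. Throughout, $k$ is an algebraically closed field of characteristic $p$, and invariants of a fibre are those of the geometric fibre. Our existence statements concern constructible conditions defined over $\FF_p$, so it suffices to prove them over some algebraically closed field.

\subsection{Newton polygons and abelian varieties}

A \emph{polygon of dimension $n$} is a convex piecewise linear function $\theta$ on $[0,2n]$ with $\theta(0)=0$, with integral break points, and with slopes $0\leq\lambda_1\leq\dots\leq\lambda_{2n}\leq1$ satisfying $\lambda_i+\lambda_{2n+1-i}=1$. Its $p$--rank is the multiplicity of the slope $0$. Inequalities between polygons are meant pointwise. Integrality of the first break point shows:
\begin{equation}\label{lowest}
\text{if $\theta$ has $p$--rank $f<n$ and $\theta(n)\leq1$, then }\theta=\ord^f\oplus\nu_{n-f}.
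\end{equation}
For $0\leq\lambda\leq\frac12$ we put
\begin{equation}\label{psi}
\psi_\theta(\lambda)=\sum_{i=1}^n\min(\lambda,\lambda_i)=\min_{0\leq i\leq n}\big(\theta(i)+(n-i)\lambda\big).
\end{equation}
Thus $\psi_\theta(\frac12)=\theta(n)$, and $\theta\geq\eta$ if and only if $\psi_\theta\geq\psi_\eta$.

In a family of principally quasi-polarized $p$--divisible groups, the locus $\{\theta\geq\xi\}$ is closed \cite[Theorem 2.3.1]{Katz}. In a universal deformation space it is empty or of pure codimension $c(\xi)$, by \cite[Theorem 4.1]{O01} and the Serre--Tate theorem. As that space is smooth, it follows that in any family over a power series ring $k[\![x_1,\dots,x_N]\!]$ all components of $\{\theta\geq\xi\}$ have codimension at most $c(\xi)$. Note that adding ordinary factors changes neither $c(\xi)$ nor $b(\xi)$.

\subsection{The $p$--rank strata}

Let $g\geq2$, and assume that $p$ is odd whenever hyperelliptic curves are mentioned. We use the following facts from \cite{FvdG,GP}, \cite[\S3]{AP1}, \cite[\S3]{AP2} and \cite[\S4]{AP3}.
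\begin{itemize}
\item[(S1)] The $p$--rank $f$ strata of $\overline\M_g$ and $\overline\HH_g$ are non-empty of pure codimension $g-f$, and the smooth curves are dense in them.
\item[(S2)] The closure of each component of $\M_g^0$ contains curves $C\cup_PE$, where $E$ is a supersingular elliptic curve, $C$ is general in some component of $\M_{g-1}^0$ and $P\in C$ is general. The same holds for $\HH_g^0$, except that $P$ is some Weierstrass point of $C$. For $g=2$, the curve $C$ is a supersingular elliptic curve.
\item[(S3)] The closure of each component of $\M_g^f$ contains a component of $\M_g^0$, and likewise for $\HH_g^f$.
\end{itemize}

\subsection{Standard deformation}\label{standard}

Let $G_1$ be a principally quasi-polarized $p$--divisible group over $k$ of local-local type, with dimension $r\geq1$ and $a$--number one. Its covariant Dieudonn\'e module has a symplectic basis $e_0,\dots,e_{r-1},e'_0,\dots,e'_{r-1}$ in normal form \cite[Lemma 2.3]{O00}. The module of a supersingular elliptic curve $E$ has a symplectic basis $\delta,\delta'$ with $F\delta=\delta'=-V\delta$, cf.\ \cite[6.1]{LO}.

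By \cite[1.12--1.15]{O00}, the universal deformation of $G_0=G_1\times E[p^\infty]$ with its polarization is defined over
\[
\Def(G_0)=\Spec k[\![s_{ab},u_b,t]\!],\qquad 0\leq a,b<r,\quad s_{ab}=s_{ba},
\]
and is given by the display
\begin{equation}\label{display}
\begin{gathered}
Fe_{b-1}=e_b\ \ (0<b<r),\qquad Fe_{r-1}=\tilde e_0,\qquad e'_{a-1}=V\tilde e_a\ \ (0<a\leq r),\\
F\delta=\delta'+[t]\delta+\sum_b[u_b]e_b,\qquad \delta'=-V\delta .
\end{gathered}
\end{equation}
Here brackets denote Teichm\"uller lifts, and
\[
\tilde e_a=e'_a+\sum_bc_{ab}e_b+[u_a]\delta\quad(a<r),\qquad \tilde e_r=\sum_bc_{rb}e_b,
\]
where $c_{ab}=c_{ab}^0+[s_{ab}]$ for $a<r$ and $c_{rb}=c_{rb}^0$. The constants $c^0_{ab}\in W(k)$ come from the normal form, and $p$ divides $c_{0b}^0$. The variables $s_{ab}$ alone define the universal deformation of $G_1$. At a point of $\Def(G_0)$ we write $\theta$ for the polygon of the deformation of $G_0$, and $\zeta$ for that of the deformation of $G_1$.

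The Lie algebra has the basis $e_0,\dots,e_{r-1},\delta$, on which $F$ acts $p$--linearly by
\begin{equation}\label{lie}
Fe_{b-1}=e_b,\qquad Fe_{r-1}=\sum_bs_{0b}e_b+u_0\delta,\qquad F\delta=\sum_bu_be_b+t\delta .
\end{equation}
The $a$--number is the corank of this operator, and the $p$--rank is zero if and only if it is nilpotent. In particular, the $a$--number is at most one wherever $t\neq0$.

Let $\omega_0,\dots,\omega_{r-1},\omega_E$ be the dual basis of invariant differentials. At the closed point, the Kodaira--Spencer map sends the product $\omega_b\omega_E$ to $\pm du_b$.

We shall take for $G_1$ the local-local part of the Jacobian of a smooth curve $C$ of $a$--number one. Then the $\omega_b$ restrict to linearly independent differentials on $C$. The first $j$ of them span the annihilator of the image of $F^j$, that is, the kernel of the $j$--th power of the Cartier operator. We call $\omega_0$, which is unique up to a scalar, the \emph{distinguished differential} of $C$.

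\section{The geometry of the deformation space}

Here we reduce the display \eqref{display} to one equation and describe the Newton strata on the divisor $t=0$. We then compare the coordinates $u_b$ with the parameters that smooth the nodes of a curve.

\subsection{A scalar equation}

Fix a point of $\Def(G_0)$ with values in an algebraically closed field $K$. Let $\Lambda=W(K)[\frac1p][F,F^{-1}]$ be the twisted Laurent ring, in which $F[x]=[x^p]F$, and put $V=pF^{-1}$. For each real number $\lambda$, the formula
\[
v_\lambda\Big(\sum_na_nF^n\Big)=\min_n\big(\mathrm{ord}_p(a_n)+n\lambda\big)
\]
defines a valuation on $\Lambda$, which extends to its skew field of fractions. The value on a fixed non-zero element is continuous in $\lambda$, and it is concave in $\lambda$ if the element lies in $\Lambda$. Put
\[
\chi=F^r-\sum_{a=0}^r\sum_{b=0}^{r-1}V^ac_{ab}F^b,\quad
w=\sum_{b=0}^{r-1}[u_b]F^b,\quad w^*=\sum_{a=0}^{r-1}V^a[u_a],\quad D=F+V .
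\]

\begin{prop}\label{scalar}
For $0\leq\lambda\leq\frac12$ we have
\[
\psi_\theta(\lambda)=v_\lambda(D-[t])+v_\lambda\big(\chi-w^*(D-[t])^{-1}w\big).
\]
\end{prop}

\begin{proof}
Use \eqref{display} to eliminate $e_b=F^be_0$, the $e'_a$ and $\delta'$. This presents the isocrystal as the left $\Lambda$--module with generators $e_0,\delta$ and relations
\[
\chi e_0-w^*\delta=0,\qquad -we_0+(D-[t])\delta=0 .
\]
The right hand side of the asserted formula, which we denote by $\Psi(\lambda)$ for all real $\lambda$, is the valuation of the Dieudonn\'e determinant of this system.

Since $\Lambda$ is euclidean, elementary row operations make the system triangular, say with diagonal entries $d_1,d_2$. Then $\Psi(\lambda)=v_\lambda(d_1)+v_\lambda(d_2)$, and the isocrystal is an extension of the two modules $\Lambda/\Lambda d_j$. The slopes of $\Lambda/\Lambda d$ are given by the Newton polygon of $d$ \cite[Ch.~IV]{Dem}. Hence $\Psi(\lambda)$ differs from $\sum_{i=1}^{2r+2}\min(\lambda,\lambda_i)$ by an affine function of $\lambda$.

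For $\lambda<0$ we have $v_\lambda(D-[t])=\lambda$, $v_\lambda(\chi)=r\lambda$, $v_\lambda(w^*)\geq0$ and $v_\lambda(w)\geq(r-1)\lambda$, so that $\Psi(\lambda)=(r+1)\lambda$. This determines the affine function:
\[
\Psi(\lambda)=\sum_{i=1}^{2r+2}\min(\lambda,\lambda_i)-(r+1)\lambda .
\]
For $\lambda\leq\frac12$, each of the last $r+1$ summands equals $\lambda$.
\end{proof}

\subsection{The divisor $t=0$}

\begin{prop}\label{tzero}
Suppose that $t=0$, and let $m$ be the least index with $u_m\neq0$, or $m=\infty$ if there is none. Then $\theta(r+1)\leq m$. For a polygon $\eta$ of dimension $r+1$, we have $\theta\geq\eta$ if and only if
\[
m\geq\eta(r+1)\qquad\text{and}\qquad\zeta(i)\geq\eta(i)\quad(0\leq i\leq r).
\]
\end{prop}

\begin{proof}
For $0<\lambda<1$ we have $v_\lambda(D)=\min(\lambda,1-\lambda)$, $v_\lambda(w)=m\lambda$ and $v_\lambda(w^*)=m(1-\lambda)$. Thus
\[
v_\lambda(w^*D^{-1}w)=m-\min(\lambda,1-\lambda).
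\]
Suppose that $\theta(r+1)>m$. By Proposition \ref{scalar}, the inequality
\[
v_\lambda(\chi-w^*D^{-1}w)>v_\lambda(w^*D^{-1}w)
\]
holds at $\lambda=\frac12$, hence near it. Then $v_\lambda(\chi)=m-\min(\lambda,1-\lambda)$ near $\frac12$, which contradicts concavity. This proves the first claim.

For the second we may therefore assume that $m\geq\eta(r+1)$, so that $m\geq\psi_\eta$. Proposition \ref{scalar} with $u=0$ shows that $v_\lambda(\chi)=\psi_\zeta(\lambda)$. By the ultrametric inequality, $\psi_\theta\geq\psi_\eta$ is now equivalent to $\lambda+\psi_\zeta(\lambda)\geq\psi_\eta(\lambda)$ on $[0,\frac12]$. By \eqref{psi} this means that
\[
\zeta(i)+(r+1-i)\lambda\geq\psi_\eta(\lambda)\qquad(0\leq i\leq r,\ 0\leq\lambda\leq\tfrac12).
\]
These inequalities hold if $\zeta(i)\geq\eta(i)$. For the converse, take for $\lambda$ the slope of $\eta$ on $[i,i+1]$.
\end{proof}

\subsection{Smoothing nodes}\label{nodes}

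Let $C$ be a smooth curve of $a$--number one, genus $r+f$ and $p$--rank $f$, and let $E$ be a supersingular elliptic curve. For some $h\geq0$, glue distinct points $P_0,\dots,P_h\in C$ to distinct points $P'_0,\dots,P'_h\in E$. The result is a stable curve $X_0$ of genus $r+1+f+h$. Let $\pi\colon X\to S=\Spec R$ be its universal deformation over $k$, and let $\mm$ be the maximal ideal of $R$. At the $j$--th node, $X$ has the equation $x_jy_j=q_j$, where $x_j$ and $y_j$ restrict to coordinates on $C$ and $E$. The $q_j$ are part of a regular system of parameters of $R$. Put $I=(q_0,\dots,q_h)$.

The Raynaud extension of $\mathrm{Pic}^0_{X/S}$ has a principally polarized abelian quotient $B$, which deforms $J(C)\times E$; see \cite[Ch.~II]{FC}. The multiplicative and \'etale parts of the closed fibre of $B[p^\infty]$ lift to a subgroup and a quotient. Discarding them leaves a principally quasi-polarized deformation $G$ of $G_0$. The $p$--divisible group of a smooth fibre of $X$ differs from the corresponding fibre of $G$ by multiplicative and \'etale factors \cite[III.7.3]{FC}. So such a fibre has the polygon $\theta\oplus\ord^{f+h}$ and the same $a$--number as $G$.

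Through the classifying map of $G$, we regard $s_{ab},u_b,t$ as elements of $\mm$, and $\omega_b,\omega_E$ as sections of $\pi_*\omega_{X/S}$. Over $R/I$ the curve is glued from deformations of $C$ and $E$, and $B$ is the product of their Jacobians. Hence $u_b\in I$, and modulo $I$ the following holds: $s$ and $t$ classify the two factors of $G$, the $\omega_b$ vanish on the elliptic component, and $\omega_E$ vanishes on the other one.

The next statement is an algebraic form of the variational formula of Fay and Yamada \cite{Fay,Yam}. Values of differentials are taken with respect to $dx_j$ and $dy_j$.

\begin{prop}\label{variation}
We have $u_b\equiv\sum_j\pm\,\omega_b(P_j)\,\omega_E(P_j')\,q_j$ modulo $\mm I$, with signs independent of $b$.
\end{prop}

\begin{proof}
Deformation theory identifies the module of continuous differentials $\Omega^1_S$ with
\[
\pi_*(\Omega^1_{X/S}\otimes\omega_{X/S})\subset\pi_*\omega_{X/S}^{\otimes2}.
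\]
This is the submodule of sections that lie in $(x_j,y_j)\,\omega_{X/S}^{\otimes 2}$ at each node. Modulo $\mm$, the form $dq_j$ corresponds up to sign to the torsion section $x_jy_j(dx_j/x_j)^2$ supported at the $j$--th node.

Over the locus of smooth curves, the Kodaira--Spencer map of the Jacobian is the multiplication of differentials \cite{OS}. It restricts to the Kodaira--Spencer map of $B$ \cite[III.9]{FC}, and hence to that of $G$. As $\Omega^1_S$ is torsion free, the latter is given by multiplication over all of $S$.

Fix a node and drop its index. There, a differential of $G$ has an expansion
\[
\Big(\alpha_0+\sum_{i\geq1}\alpha_ix^i+\sum_{i\geq1}\beta_iy^i\Big)\frac{dx}{x},\qquad\alpha_i,\beta_i\in R .
\]
Its square lies in $\Omega_S^1$, so $q$ divides $\alpha_0^2$, and therefore $\alpha_0$. For $\omega_b$, all $\beta_i$ lie in $\mm$ and $\alpha_1\equiv\omega_b(P)$. For $\omega_E$, all $\alpha_i$ lie in $\mm$ and $\beta_1\equiv-\omega_E(P')$. Since $xy=q\in\mm$, multiplying out gives
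\[
\omega_b\omega_E\equiv-\omega_b(P)\,\omega_E(P')\,xy\,(dx/x)^2\pmod{\mm\cdot(x,y)}.
\]
Away from the nodes the product vanishes modulo $\mm$. This computes $du_b$ at the closed point, and the claim follows because $u_b\in I$ and $I\cap\mm^2=\mm I$.
\end{proof}

\section{Newton polygons via elliptic curves}

We now apply the scalar equation to curves. A node at which the distinguished differential does not vanish gives the generic polygon, and a node at one of its zeros gives a formal summand. Several nodes at once give the deeper strata.

\subsection{The distinguished differential}

Let $K$ be an algebraic closure of $k(\!(z)\!)$, with valuation $v$ and valuation ring $\OO$.

\begin{klem}
Let $C$ be a smooth curve of genus $r\geq1$, $p$--rank zero and $a$--number one, and let $P\in C$ satisfy $\omega_0(P)\neq0$. Consider a stable curve $X$ over $k[\![z]\!]$ with closed fibre $C\cup_PE$, where $E$ is supersingular, and suppose that $X_K$ is smooth of $p$--rank zero. Then:
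\begin{itemize}
\item[(i)] $X_K$ has $a$--number one and Newton polygon $\nu_{r+1}$.
\item[(ii)] The distinguished differential of $X_K$ is non-zero at every point that specializes to a point of $E\setminus\{P\}$, or to a point of $C\setminus\{P\}$ where $\omega_0\neq0$.
\item[(iii)] If $r\geq2$ and $C$ has a point where $\omega_0=0$ and $\omega_1\neq0$, then so does $X_K$.
\end{itemize}
\end{klem}

\begin{proof}
We pull back the parameters of Section \ref{nodes}, with $h=0$, to $k[\![z]\!]$. Then $q\neq0$, and Proposition \ref{variation} gives $v(u_b)\geq v(u_0)=v(q)$ for all $b$. If $t$ were zero, the operator \eqref{lie} would be bijective. Thus $t\neq0$, and the $a$--number of $X_K$ is one. Normalize $v(t)=1$, and put $\kappa=v(u_0)>0$.

For $0<\lambda<1$ we have $v_\lambda(D-[t])=0$, and the series
\[
\chi+\sum_{n\geq0}w^*[t^{-1}]\big(D[t^{-1}]\big)^nw=\sum_{n\in\mathbb Z}A_nF^n
\]
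converges for $v_\lambda$ to $\chi-w^*(D-[t])^{-1}w$. The $A_n$ lie in $W(K)$ and do not depend on $\lambda$. By Proposition \ref{scalar},
\begin{equation}\label{coefficients}
\psi_\theta(\lambda)=\min_n\big(\mathrm{ord}_p(A_n)+n\lambda\big)\qquad(0<\lambda\leq\tfrac12).
\end{equation}
We examine the two coefficients $A_r$ and $A_0$.

Since the $p$--rank is zero, $\psi_\theta(\lambda)=(r+1)\lambda$ for small $\lambda>0$. Hence $p$ divides $A_r$. Modulo $p$, only words without the letter $V$ contribute to $A_r$, so
\begin{equation}\label{Ar}
1+\sum_{n=1}^r\frac{u_0\,u_{r-n}^{p^n}}{t^{1+p+\dots+p^n}}=0 .
\end{equation}
The $n$--th summand has valuation at least
\[
\epsilon_n=\kappa(1+p^n)-(1+p+\dots+p^n)=\kappa+\frac1{p-1}+p^n\Big(\kappa-\frac p{p-1}\Big),
\]
with equality for $n=r$. If $\kappa\geq p/(p-1)$, all $\epsilon_n$ are positive, contradicting \eqref{Ar}. So $\kappa<p/(p-1)$. Then $\epsilon_n$ is strictly decreasing in $n$, and \eqref{Ar} forces $\epsilon_r=0$. We conclude that
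\begin{equation}\label{kappa}
1\leq\kappa=\frac{1+p+\dots+p^r}{1+p^r}<\frac p{p-1}.
\end{equation}

Modulo $p^2$, only words containing at most one $F$ and one $V$ contribute to $A_0$. Writing $\chi_0\in W(\OO)$ for the constant coefficient of $\chi$, we find
\[
A_0\equiv\chi_0+[u_0^2/t]+p[\mu]\pmod{p^2},
\]
where
\[
\mu=\frac{u_0^2}{t^{2+p}}+\frac{u_0^2}{t^{2+1/p}}+\frac{2u_0u_1^{1/p}}{t^{1+1/p}}+\frac{u_1^{2/p}}{t^{1/p}}
\]
and $u_1=0$ if $r=1$. By \eqref{kappa}, the element $u_0^2/t$ and the last two terms of $\mu$ lie in $\OO$. The first term of $\mu$ has smaller valuation than the second, and this valuation is
\[
2\kappa-2-p<\frac{2p}{p-1}-2-p\leq0 .
\]
Thus $\mu\notin\OO$. Now $p[\mu]$ has the Witt coordinates $(0,\mu^p,0,\dots)$, so it is not congruent modulo $p^2$ to an element of $W(\OO)$. Therefore $p^2$ does not divide $A_0$. By \eqref{coefficients} we get $\theta(r+1)=\psi_\theta(\frac12)\leq1$, and (i) follows from \eqref{lowest}.

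For (ii), note that the image of the operator \eqref{lie} is spanned by $e_1,\dots,e_{r-1}$ and $F\delta$. So the distinguished differential of $X_K$ is
\[
\omega_0'=\omega_0-(u_0/t)\,\omega_E,\qquad\text{where }0\leq v(u_0/t)<v(q)
\]
by \eqref{kappa}. Let $Q\in X(\OO)$ specialize to a smooth point, and evaluate differentials at $Q$ using a local generator of the relative dualizing sheaf. If $Q$ specializes to $E$, then $\omega_0(Q)\in q\OO$ and $\omega_E(Q)$ is a unit, so $\omega_0'(Q)\neq0$. If $Q$ specializes to $C$, then $\omega_E(Q)\in q\OO$, so $\omega_0'(Q)$ and $\omega_0(Q)$ agree modulo the maximal ideal. This proves (ii).

For (iii), the image of $F^2$ has dimension $r-1$ and is spanned by $e_2,\dots,e_{r-1}$ and $Fe_{r-1}$. Its annihilator is spanned by $\omega_0'$ and
\[
\omega_1'=\omega_1-(s_{01}/u_0)\,\omega_E .
\]
By Weierstrass preparation, the given zero of $\omega_0$, which differs from $P$, is the specialization of a zero $Q$ of $\omega_0'$. As $\omega_E(Q)\in q\OO=u_0\OO$ and $v(s_{01})>0$, the value $\omega_1'(Q)$ is a unit.
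\end{proof}

\subsection{The generic polygon}

\begin{proof}[Proof of Theorem A]
First let $f=0$. We use induction on $g$, and in the hyperelliptic case we prove in addition that the distinguished differential of the generic curve vanishes at no Weierstrass point. The induction starts with supersingular elliptic curves, for which all assertions are clear.

Let $\mathcal W$ be a component of $\M_g^0$ or $\HH_g^0$, and choose a curve $C\cup_PE$ in its closure as in (S2). By induction, $C$ has $a$--number one. Moreover $\omega_0(P)\neq0$: in the first case because $P$ is general, and in the second by the additional assertion. Choose an arc through this point whose generic point lies in $\mathcal W$. By the Key-Lemma, the curve $X_K$ has $a$--number one and polygon $\nu_g$.

In the hyperelliptic case, $p$ being odd, the $2g+2$ Weierstrass points of $X_K$ specialize to the $2g-1$ Weierstrass points of $C$ other than $P$ and to three points of $E\setminus\{P\}$. So part (ii) of the Key-Lemma gives the additional assertion for $X_K$. All these properties are open in $\mathcal W$, and hence hold at its generic point.

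Now let $0<f<g$. By (S3), the generic point of any component specializes to a curve with $a$--number one and polygon $\nu_g$. Its $a$--number is thus at most one, and it is not zero because $f<g$. Its polygon satisfies $\theta(g)\leq1$, and we conclude by \eqref{lowest}.
\end{proof}

\subsection{A one-dimensional formal summand}

\begin{cor}
For every prime $p$ and every $g\geq3$ there is a smooth curve of genus $g$ over $\overline{\FF}_p$ whose formal Jacobian is the product of a one-dimensional formal group of height $g$ and its Serre dual.
\end{cor}

\begin{proof}
For each $r\geq2$ there is a curve $C$ of genus $r$, $p$--rank zero and $a$--number one with a point $P$ such that $\omega_0(P)=0\neq\omega_1(P)$. For $r=2$ this follows from Theorem A, since the canonical system has no base point. The inductive step is part (iii) of the Key-Lemma, applied to a smoothing provided by (S1).

Take $r=g-1$, and let $S$ be the deformation space of $C\cup_PE$. Write $u_b=q\tilde u_b$. By Proposition \ref{variation}, $\tilde u_0\in\mm$ and $\tilde u_1$ is a unit. Consider the loci
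\[
Z_1=\{t=s_{00}=\dots=s_{0,r-1}=0\},\qquad Z=Z_1\cap\{\tilde u_0=0\}.
\]
The components of $Z$ have codimension at most $r+2$. The locus $Z_1\cap\{q=0\}$ consists of the nodal curves of $p$--rank zero, and has pure codimension $r+2$ by (S1). Each of its components contains the arc $\Gamma$ along which $C$ and $E$ stay fixed and only $P$ moves. Proposition \ref{variation}, applied to the curve at the geometric generic point of $\Gamma$, shows that $\tilde u_0$ is not identically zero on $\Gamma$. Hence $Z\cap\{q=0\}$ has codimension at least $r+3$.

A generic point of $Z$ is therefore a smooth curve with $t=u_0=0$ and $u_1\neq0$. By \eqref{lie} it has $p$--rank zero and $a$--number two. By Proposition \ref{tzero} and \eqref{lowest} its polygon is $\nu_g$.

It remains to see that a Dieudonn\'e module $M$ with these invariants splits. Let $M^1$ and $M^2$ be its projections to the isotypic parts of slope $1/g$ and $1-1/g$, and put $M_i=M\cap M^i$. The submodules of finite colength of $M^1$ are the $F^jM^1$, and $VM^1=F^{g-1}M^1$. The same holds for $M^2$ with $F$ and $V$ interchanged. The module $L=M^1/M_1\cong M^2/M_2$ thus satisfies $VL=F^{g-1}L$ and $FL=V^{g-1}L$. As $g\geq3$ and both operators are nilpotent on $L$, we get $FL=VL=0$.

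If $L\neq0$, then $M_1=FM^1$ and $M_2=VM^2$, and $M$ is spanned over $M_1\oplus M_2$ by one element $(x,y)$ with $x\notin M_1$ and $y\notin M_2$. Modulo $F^2M^1\oplus V^2M^2\subset FM+VM$, its images under $F$ and $V$ are $(Fx,0)$ and $(0,Vy)$. So $FM+VM=M_1\oplus M_2$, and the $a$--number would be one. Therefore $L=0$ and $M=M^1\oplus M^2$. The two summands have height $g$ and dimensions $g-1$ and $1$, and the polarization puts them in duality.
\end{proof}

\subsection{Landweber's criterion for Newton strata}

Over a regular ring, Landweber's criterion amounts to the statement that the height strata have the expected codimension. Accordingly, call a polygon $\xi$ of dimension $g\geq2$ \emph{regular} if there is a smooth curve $C$ over $k$ with polygon $\xi$ and $a$--number one, such that every component of $\{\theta\geq\xi\}\subset\M_g$ through $C$ has codimension $c(\xi)$. It suffices to find one component of this codimension whose generic point has polygon $\xi$ and $a$--number one, since a general $k$--point of it will do.

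The map from a universal deformation space to $\overline\M_g$ is flat, so such a component may be looked for in a deformation space. The following observation is due to Pries \cite[Theorem 6.4]{P19}, apart from the $a$--number.

\begin{prop}\label{ordinary}
If $\xi$ is regular, then so is $\xi\oplus\ord$.
\end{prop}

\begin{proof}
Attach an ordinary elliptic curve to $C$ at one point. In the deformation space of this curve, the locus $\{\theta\geq\xi\oplus\ord\}$ meets the boundary divisor in codimension $c(\xi)$ within that divisor. So its components have codimension $c(\xi)$ and are not contained in the boundary. By semicontinuity, their generic points have the required polygon and $a$--number.
\end{proof}

Now let $\eta$ be a polygon of dimension $r+1\geq3$ and $p$--rank zero. Define its \emph{truncation} $\xi$ as the lower convex hull of the points
\[
\big(i,\lceil\eta(i)\rceil\big)\quad\text{and}\quad\big(2r-i,\ r-i+\lceil\eta(i)\rceil\big),\qquad0\leq i\leq r .
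\]
This is a polygon of dimension $r$ and $p$--rank zero. The symmetric extension of $\eta|_{[0,r]}$ to $[0,2r]$ is convex and lies below these points. Hence
\begin{equation}\label{truncation}
\eta(i)\leq\xi(i)\leq\lceil\eta(i)\rceil\qquad(0\leq i\leq r).
\end{equation}
Since break points are integral, a polygon $\zeta$ of dimension $r$ satisfies $\zeta(i)\geq\eta(i)$ for all $i\leq r$ if and only if $\zeta\geq\xi$.

\begin{prop}\label{step}
Put $h=\lceil\eta(r+1)\rceil$. If $\xi\oplus\ord^f$ is regular, then so is $\eta\oplus\ord^{f+h}$.
\end{prop}

\begin{proof}
We have $h\leq r$, and $c(\eta)=c(\xi)+h$ by \eqref{truncation}. Let $C$ be a curve that exhibits the regularity of $\xi\oplus\ord^f$. Attach a supersingular elliptic curve $E$ at $h+1$ general points $P_0,\dots,P_h$ of $C$, and use the notation of Section \ref{nodes}. As the $\omega_b$ are linearly independent on $C$, Proposition \ref{variation} and Nakayama's lemma give
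\begin{equation}\label{ideal}
I=(u_0,\dots,u_{h-1},q_j)\ \text{ for each }j,\qquad I=(u_0,\dots,u_h)\ \text{ if }h<r .
\end{equation}
Consider the closed subsets
\[
Y=\{\theta\geq\eta\},\qquad Z=\{t=u_0=\dots=u_{h-1}=0,\ \zeta\geq\xi\}
\]
of $S$. By Proposition \ref{tzero}, $Y\cap\{t=0\}=Z$. Both contain the closed point, where $\theta=\xi\oplus\nu_1$.

The components of $Z$ have codimension at most $c(\xi)+h+1$. By \eqref{ideal}, $Z\cap\{q_j=0\}$ is the locus where no node is smoothed, the elliptic component is supersingular, and the other component has polygon at least $\xi\oplus\ord^f$. By the choice of $C$, this locus has pure codimension $(h+1)+1+c(\xi)$. It follows that $Z$ has pure codimension $c(\eta)+1$, and that no $q_j$ vanishes at a generic point of $Z$.

We claim that $\theta=\eta$ at such a point. We know that $\theta\geq\eta$, so by convexity and symmetry it suffices to show that $\theta(i)\leq\eta(i)$ at each break point $i\leq r+1$ of $\eta$. If $i\leq r$, then semicontinuity and \eqref{truncation} give
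\[
\theta(i)\leq(\xi\oplus\nu_1)(i)=\xi(i)=\eta(i).
\]
If $r+1$ is a break point, then $h=\eta(r+1)<(r+1)/2$, so $h<r$. By \eqref{ideal} we have $u_h\neq0$ at our point, and Proposition \ref{tzero} gives $\theta(r+1)\leq h$. This proves the claim.

Let $Y'$ be a component of $Y$ containing a component of $Z$. Its codimension is at most $c(\eta)$, while $Y'\cap\{t=0\}\subset Z$ has codimension at least $c(\eta)+1$. Thus $Y'$ has codimension $c(\eta)$, and $t\neq0$ at its generic point. This point specializes to a generic point of $Z$, so it is a smooth curve with polygon $\eta\oplus\ord^{f+h}$. Its $a$--number is one because $t\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If the $p$--rank is at least $g-1$, the polygon is determined by it and (S1) applies. Otherwise write the polygon as $\eta\oplus\ord^f$, where $\eta$ has $p$--rank zero and dimension $n\geq2$, and $f\geq b(\eta)$. By Proposition \ref{ordinary}, it suffices to show that $\eta\oplus\ord^{b(\eta)}$ is regular. We use induction on $n$.

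If $\eta(n)\leq1$, then $\eta=\nu_n$ and $b(\eta)=0$. The locus $\{\theta\geq\nu_n\}$ is $\M_n^0$, which has codimension $n=c(\nu_n)$. So $\nu_n$ is regular by Theorem A.

If $\eta(n)>1$, then $n\geq3$ and $h=\lceil\eta(n)\rceil\geq2$. By \eqref{truncation}, the truncation $\xi$ of $\eta$ satisfies $b(\eta)=b(\xi)+h$. By induction $\xi\oplus\ord^{b(\xi)}$ is regular, and Proposition \ref{step} completes the proof.
\end{proof}

\begin{rmk}
In particular, every polygon occurs for a smooth curve after adding an explicit number of ordinary factors, independent of $p$. For instance, a supersingular part of dimension $r\geq2$ occurs together with every $p$--rank $f\geq\lfloor(r+1)^2/4\rfloor-2$.
\end{rmk}

\begin{cor}
In every characteristic, every symmetric Newton polygon $\xi$ of dimension $g\geq2$ with $c(\xi)\leq2g/3$ belongs to a smooth curve of genus $g$.
\end{cor}

\begin{proof}
Let $f$ be the $p$--rank of $\xi$. Among the numbers $\lceil\xi(i)\rceil$ with $1\leq i\leq g$, suppose that $d$ are equal to one and $e$ are larger. Then $g=f+d+e$, $c(\xi)=d+b(\xi)$ and $2e\leq b(\xi)$. Therefore
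\[
f=g-d-e\geq\tfrac32\big(d+b(\xi)\big)-d-\tfrac12b(\xi)\geq b(\xi),
\]
and Theorem B applies.
\end{proof}

\end{document}
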